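# Harmonic measure on Ahlfors regular sets: a quantitative local F. and M. Riesz theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akman, Azzam and Mourgoglou proved that if the complement of a domain in $\mathbb R^{d+1}$ has uniformly large $d$-content, then harmonic measure is absolutely continuous on every Ahlfors regular surface that splits space into two NTA domains. We extend this to all uniformly rectifiable sets with John complement. We then show that *every* Ahlfors regular set is allowed if the complement of the domain is thick in some dimension $s>d$, or if the domain satisfies a scale-invariant homological analogue of simple connectivity. In each case we obtain a power estimate. This gives a Bishop–Jones theorem for quasiconformal balls in all dimensions.

## 1. Introduction

Let $n=d+1\ge2$, let $\Omega\subset\mathbb R^n$ be open, and put $F=\mathbb R^n\setminus\Omega$. We write $\omega^X$ for harmonic or elliptic measure. If $\Omega$ is unbounded, the measure of a bounded set is the limit of its measures in $\Omega\cap B(0,R)$. The content $\mathcal H^s_\infty(S)$ is the infimum of $\sum r_i^s$ over covers of $S$ by balls of radii $r_i$. Ahlfors regularity and uniform rectifiability always refer to dimension $d$.

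Fix $0<c_0<1$ and $0<r_0\le\infty$.

* $F$ is **$s$-thick at $x$** if $\mathcal H^s_\infty(F\cap B(x,r))\ge c_0r^s$ for $0<r<r_0$.
* A closed set $\Gamma$ has **John complement** if every $y\notin\Gamma$ is the starting point of a 1-Lipschitz path $\gamma:[0,r_0)\to\mathbb R^n$ with $\operatorname{dist}(\gamma(t),\Gamma)\ge c_0t$. The complement need not be connected.
* $\Omega$ is **locally acyclic** if the map $H_k(\Omega\cap B)\to H_k(\Omega\cap c_0^{-1}B)$ in integral singular homology is zero for $1\le k\le d$ and every ball $B$ of radius less than $r_0$. Simply connected planar domains have this property, as do quasiconformal images of a ball (Lemma 5).
* A real uniformly elliptic operator $L=-\operatorname{div}A\nabla$, not necessarily symmetric, is a **KP operator** if the measure $\big(\sup_{B(y,\delta(y)/2)}\delta|\nabla A|^2\big)\,dy$ on $\Omega$ gives mass at most $Cr^d$ to balls of radius $r<r_0$ centred on $\partial\Omega$. Here $\delta=\operatorname{dist}(\cdot,\partial\Omega)$.

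### Previous results

Bishop and Jones [BJ] proved that harmonic measure of a simply connected planar domain is absolutely continuous on every rectifiable curve. Wu [Wu] showed that this fails for a topological ball in $\mathbb R^3$, even on a plane. To my knowledge, the best results of this local kind in all dimensions are the following. Each concludes that $\omega\ll\mathcal H^d$ on $\Gamma\cap\partial\Omega$.

* **Wu [Wu].** $\Omega$ has exterior corkscrews, and $\Gamma$ splits space into two NTA domains whose harmonic measures are absolutely continuous.
* **Azzam [Az].** $\Omega$ is NTA, and $\Gamma$ is any Ahlfors regular set.
* **Akman–Azzam–Mourgoglou [AAM, Theorem I].** $F$ is $d$-thick at all points of $\partial\Omega$ in the region considered, and $\Gamma$ is Ahlfors regular and splits space into two NTA domains. KP operators are allowed.

When the *whole* boundary is Ahlfors regular, there is a quantitative theory [DJ, Se, BL, AHMMT]. We make no assumption on the measure of the whole boundary.

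### New results

**Theorem 1.** *Let $E\subset\partial\Omega$ be a Borel set and $\mu$ a Radon measure with*
$$c_0r^d\le\mu(B(x,r))\le c_0^{-1}r^d\qquad(x\in E,\ 0<r<r_0).\tag{1.1}$$
*For example, $E$ may be any Borel subset of $\partial\Omega$ lying in an Ahlfors regular set. Assume one of the following.*

*(a) For some $s\in(d,n]$, $F$ is $s$-thick at every point of $E$.*

*(b) $F$ is $d$-thick at every point of $E$, and $\mu=\mathcal H^d|_\Gamma$ for a uniformly rectifiable set $\Gamma\supset E$ with John complement.*

*(c) $\Omega$ is locally acyclic.*

*Then harmonic measure satisfies*
$$\omega^X(E)\le C\left(\frac{\mathcal H^d_\infty(E)}{\min\{r_0,\operatorname{dist}(X,E)\}^d}\right)^{\beta}\qquad(X\in\Omega).\tag{1.2}$$
*The same holds for the elliptic measure of a KP operator, if in cases (a) and (b) we also assume*

**(BB)** *$F$ is $d$-thick at every point of $\partial\Omega$ within distance $r_0$ of $E$.*

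*The constants $C,\beta>0$ depend only on $d,c_0$ and, where relevant, on $s$ and the uniform rectifiability, ellipticity and KP constants.*

The surfaces in [AAM] are uniformly rectifiable [DJ, Se] and have John complement, so (b) contains [AAM, Theorem I]. It makes that theorem quantitative and removes the Harnack chain and separation hypotheses on $\Gamma$. For the Laplacian, it needs thickness only at points of $E$.

Parts (a) and (c) require no rectifiability or topology of the set containing $E$. Part (a) removes both the interior corkscrews and the Harnack chains from Azzam's result as stated above. Part (c) is a higher-dimensional Bishop–Jones theorem for Ahlfors regular sets. We do not recover the parts of [BJ] and [Wu] in which (1.1) fails.

**Corollary 2.** *Let $\Gamma$ be any Ahlfors regular set.*

1. *For every open set $\Omega$, harmonic measure is absolutely continuous with respect to $\mathcal H^d$ on*
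$$\{x\in\Gamma\cap\partial\Omega:\ \liminf_{r\to0}r^{-n}|B(x,r)\setminus\Omega|>0\}.$$
2. *Suppose $\Omega$ is a bounded domain that has exterior corkscrews or is a quasiconformal image of a ball. Then $\omega\ll\mathcal H^d$ on $\Gamma\cap\partial\Omega$, and $\omega$-almost every point of this set is the vertex of an open truncated cone in $\Omega$.*

*Proof.* The set in (1) is a countable union of closed sets satisfying (a) with $s=n$. Absolute continuity in (2) follows from (a), or from (c) and Lemma 5. In both cases $F$ is $d$-thick along $\partial\Omega$ (see Lemma 4). For such domains, [AAM, Theorem III] says that absolute continuity on a set of finite $\mathcal H^d$-measure implies the cone condition $\omega$-almost everywhere on it. ∎

Known examples show that the hypotheses are needed.

* By [BJ, Lemma 8.1], absolute continuity can fail when $F$ is an Ahlfors regular subset of an Ahlfors regular curve. So $s=d$ is not allowed in (a), and the John condition cannot be dropped from (b).
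* Uniform rectifiability cannot be dropped from (b). Take $F=\Gamma$ to be the four-corner Cantor set and apply [AHM+].
* In (a), condition (1.1) cannot be replaced by $\mathcal H^d(\partial\Omega)<\infty$ [AMT].
* By Wu's example, local acyclicity cannot be replaced by contractibility.

### Method

As in [Wu, AAM], the task is to bound $v=1-\omega^{\bullet}(E)$ from below. If this fails, we consider the flat blow-ups in which $v$ tends to zero on one side. If any exist, we choose one for which the density of $\mu$ is *least*. Wrinkling an impermeable surface increases its area, so minimality forces the surface to have many holes. Through these holes $v$ becomes small on both sides, which contradicts each of (a), (b), (c). The case with no such flat blow-up is easier. The stopping times are in the style of David and Semmes [DS], and the self-improvement in Section 3 is in the spirit of Bennewitz and Lewis [BL].

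We write $y=(y',y_n)$ and $\pi(y)=y'$. We normalize $\mathcal H^d$ to be Lebesgue measure on hyperplanes. "Vitali" refers to the $5r$-covering lemma.

## 2. Geometric lemmas

**Lemma 3.** *If $|S\cap B|\ge\kappa|B|$ for every ball $B$ in a family $\mathcal B$, where $0<\kappa\le 1$, then $\mathcal H^d_\infty(\bigcup\mathcal B)\le C\kappa^{-1}\mathcal H^d_\infty(S)$.*

*Proof.* Cover $S$ by balls $D_i$ of radii $\rho_i$ with $\sum\rho_i^d<\infty$. A ball $B\in\mathcal B$ that meets some $D_i$ with $\rho_i\ge r_B$ lies in $3D_i$. For every other $B$, comparing volumes gives $\kappa r_B^d\le\sum_{D_i\subset3B}\rho_i^d$. Apply Vitali to these balls $3B$. ∎

The next lemma is close to Väisälä's wall theorem [Vä].

**Lemma 4.** *Let $\Omega$ be locally acyclic. There is $\varepsilon_0=\varepsilon_0(d,c_0)>0$ with the following property. Let $Q\subset\mathbb R^n$ be a cube of side $r<r_0$, triangulated with mesh at most $\varepsilon_0r$. Suppose a continuous map $f$ from the 1-skeleton into $\Omega$ satisfies $|f(y)-y|\le\varepsilon_0r$. Then $\frac12Q\subset\Omega$.*

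*Moreover, after decreasing $c_0$, $F$ is $d$-thick at each of its points.*

*Proof.* The map $f$ induces a chain map $f_\#$ from the simplicial chains of the 1-skeleton to the singular chains of $\Omega$. Extend it by induction on dimension. If $\sigma$ is a $(k+1)$-simplex with $1\le k\le d$, then $f_\#\partial\sigma$ is a $k$-cycle in $\Omega$ within distance $C_k\varepsilon_0r$ of $\sigma$. By hypothesis it bounds a chain $f_\#\sigma$ in $\Omega$ within distance $C_{k+1}\varepsilon_0r$ of $\sigma$. Choose $\varepsilon_0$ so that all these distances are less than $r/8$.

Let $x\in\frac12Q$. For $\sigma\subset\partial Q$, the $r/8$-neighbourhood of $\sigma$ is convex and misses $x$. By the acyclic carrier theorem, $f_\#[\partial Q]$ is homologous to $[\partial Q]$ in $\mathbb R^n\setminus\{x\}$, so it does not bound there. It bounds $f_\#[Q]$ in $\Omega$. Hence $x\in\Omega$.

For the last claim, centre $Q$ at $x\in F$ and use a triangulation with boundedly many edges. Move the vertices by independent uniform vectors in $B(0,\varepsilon_0r)$, and extend affinely to the edges. The image of each point of an edge has probability density at most $Cr^{-n}$. An edge therefore meets a given ball of radius $\rho$ with probability at most $C(\rho/r)^d$. If $r^{-d}\mathcal H^d_\infty(F\cap B(x,2nr))$ were small, some choice would avoid $F$, and the first part would give $x\in\Omega$. ∎

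**Lemma 5.** *If $f$ is a quasiconformal map of the unit ball onto $\Omega$, then $\Omega$ is locally acyclic, with $r_0=\infty$ and $c_0$ depending only on $n$ and the dilatation.*

*Proof.* We use the diameter form of the Gehring–Hayman inequality (cf. [HN]): if $z$ lies on the hyperbolic geodesic between the ends of a path $\alpha$, then $\operatorname{dist}(f(z),f\alpha)\le C\operatorname{diam}f\alpha$.

To prove it, normalize $z=0$ and suppose $\rho=\operatorname{dist}(0,\alpha)>0$. Then $\operatorname{diam}\alpha\ge2\rho$. Put $D=\overline B(0,\rho/2)$. The curves joining $D$ to $\alpha$ in the unit ball have modulus at least $c_n$, so $\operatorname{dist}(fD,f\alpha)\le C\operatorname{diam}f\alpha$. The curves joining $D$ to $\partial B(0,\rho)$ have modulus at most $C_n$, so
$$\operatorname{diam}fD\le C\operatorname{dist}(fD,f\partial B(0,\rho))\le C\operatorname{dist}(fD,f\alpha).$$
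This proves the inequality. Consequently each component of $\Omega\cap B$ contracts in $\Omega\cap CB$ along images of geodesics. ∎

## 3. Reduction to a lower bound

Fix one of the cases of Theorem 1 and the constants listed there. We may assume that $E$ is compact and $r_0<\infty$. Extend $A$ by the identity on $F$. By Lemma 4, we may assume (BB) in case (c). Thus (BB) holds whenever $L\ne-\Delta$. Put $E^*=\{y:\operatorname{dist}(y,E)<r_0/100\}$.

We use standard potential theory from [HKM]. In particular, bounded $L$-superharmonic functions are lower semicontinuous supersolutions in $W^{1,2}_{\rm loc}$.

A **configuration** consists of data $(\Omega,L,E,\mu,r_0)$ satisfying the fixed hypotheses, together with:

* a nonempty finite union $K$ of closed balls centred on $E$;
* an $L$-superharmonic function $v:\mathbb R^n\setminus K\to[0,1]$ that solves $Lv=0$ in $(\Omega\cap E^*)\setminus K$ and equals 1 on $F\setminus K$ outside an $\mathcal H^d$-null set.

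Similarities of $\mathbb R^n$ act on configurations, with $\mu$ scaled like $\mathcal H^d$.

**Proposition 6.** *There is $\eta\in(0,1)$ such that, in every configuration, $v(X)\ge\eta$ whenever*
$$0<\operatorname{dist}(X,K)\le\eta r_0,\qquad \mathcal H^d_\infty(K\cap B(X,r))\le\eta r^d\ \text{ for all }r>0.$$

*Proof of Theorem 1 from Proposition 6.* For large $R$, extend $Y\mapsto\omega^Y_{\Omega\cap B(0,R)}(E)$ by zero, and let $u$ be its upper semicontinuous regularization. Irregular boundary points form a polar set. Hence $u$ is $L$-subharmonic off $E$ and vanishes on $F\setminus E$ outside a polar set, which is $\mathcal H^d$-null.

Let $\sigma_0>2^d\mathcal H^d_\infty(E)$. Choose $K_0\supset E$ to be a finite union of closed balls centred on $E$ with $\sum r_i^d\le\sigma_0$.

Suppose $K_k=\bigcup\overline B(x_i,r_i)$ is given, with $\sum r_i^d\le\sigma_k$. Call $Y\notin\bigcup B(x_i,3r_i)$ *bad* if $\mathcal H^d_\infty(K_k\cap B(Y,r_Y))>\eta r_Y^d$ for some $r_Y>0$. Every ball of $K_k$ meeting $B(Y,r_Y)$ then has $r_i<r_Y/2$, so
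$$\eta r_Y^d<\sum_{x_i\in B(Y,2r_Y)}r_i^d.$$
By Vitali, the bad points are covered by finitely many balls $B(x_i,12r_Y)$ with $\sum r_Y^d\le\sigma_k/\eta$. Let $K_{k+1}$ be the closure of the union of these balls and the balls $B(x_i,3r_i)$. We may take $\sigma_{k+1}=C_1\sigma_k$, where $C_1=3^d+12^d/\eta$.

Let $M_k=\sup_{\mathbb R^n\setminus K_k}u$. Suppose $M_k>0$ and $\sigma_{k+1}\le(\eta r_0)^d$. Then Proposition 6 applies to $K_k$ and $v=1-u/M_k$ at every point of $\partial K_{k+1}$. The maximum principle gives $M_{k+1}\le(1-\eta)M_k$.

If $C_1^k\sigma_0<(\eta\min\{r_0,\operatorname{dist}(X,E)\})^d$, then $X\notin K_k$, so $u(X)\le(1-\eta)^k$. Optimizing in $k$ and $\sigma_0$, and letting $R\to\infty$, gives (1.2). ∎

## 4. Estimates for $v$

In this section we fix a configuration. All balls, including the indicated dilates, are assumed to lie in $E^*$. This will be automatic in the applications. We write $v_B$ for the mean of $v$ over $B$.

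**Lemma 7.** *Let $B$ have radius $r$ and satisfy $4B\cap K=\emptyset$.*

1. *$v_B\le Cv_{2B}\le C'\inf_Bv$.*
2. *If $v_B\le t/2$, then $\mathcal H^d_\infty(B\cap\{v>t\})\le Ct^{-2}r\int_B|\nabla v|^2$.*
3. *$\mathcal H^d_\infty(B\cap\{v>\frac12\})\le Cr^d(\inf_Bv)^{1/2}$.*
4. *Under (BB), there is $c_1>0$ such that $B\subset\Omega$ whenever $8B\cap K=\emptyset$ and $\inf_Bv<c_1$.*

*Proof.* Part (1) is the weak Harnack inequality.

For (2), let $y\in B$ and $v(y)>t$. The mean of $v$ over $B\cap B(y,\rho)$ exceeds $t$ for small $\rho$, and is at most $t/2$ for $\rho=2r$. Suppose $\int_{B\cap B(y,\rho)}|\nabla v|^2\le ct^2\rho^d/r$ for all $\rho\le2r$. Poincaré's inequality then bounds the change in the mean between $\rho$ and $\rho/2$ by $Ct\sqrt{c\rho/r}$. For small $c$ this is impossible. So the reverse inequality holds for some $\rho$, and Vitali gives (2).

For (3), test with $(v+\varepsilon)^{-1/2}\zeta^2$, where $\zeta$ is a cutoff, and let $\varepsilon\to0$. Since $v\le1$, this gives $\int_B|\nabla v|^2\le Cr^{n-2}v_{2B}^{1/2}$. Now use (1) and (2); the case $v_B>1/4$ is trivial.

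For (4), if $B$ meets $F$, then (BB) gives $\mathcal H^d_\infty(F\cap2B)\ge cr^d$. Apply (3) to $2B$. ∎

By (1), the infima of $v$ over the balls of a Harnack chain of bounded length in $\mathbb R^n\setminus K$ are comparable. We refer to this as "Harnack".

We also use the $A_\infty$ theorem in the following form. Let $D\subset E^*$ be a Lipschitz domain of diameter comparable to 1, with $D\subset\Omega$ if $L\ne-\Delta$. If $X_0\in D$ is at distance comparable to 1 from $\partial D$, then
$$\mathcal H^d(\Sigma)\le C\,\omega_D^{X_0}(\Sigma)^\alpha\qquad\text{for Borel }\Sigma\subset\partial D.\tag{4.1}$$
The constants $C,\alpha>0$ are uniform when the Lipschitz character is bounded. This is due to Dahlberg [Da] for the Laplacian and to Kenig and Pipher [KP] for KP operators. The KP condition passes to subdomains by [AAM, Lemma A.1]. We make no other use of that condition.

**Lemma 8.** *For each $\varepsilon>0$ there is $\eta>0$ with the following property. Let $U=\{y_n>\phi(y')\}$, where $\phi$ is 1-Lipschitz. Let $p\in\partial U$, and assume $U\cap B(p,100r)\cap K=\emptyset$. If $v(X)\le\eta$ for some $X\in U\cap B(p,r)$ with $\operatorname{dist}(X,\partial U)\ge\varepsilon r$, then*
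$$\mathcal H^d_\infty\big(U\cap B(p,r)\cap\{v>\varepsilon\}\big)\le\varepsilon r^d.$$

*Proof.* Normalize $p=0$ and $r=1$. Put $h(y)=y_n-\phi(y')$ and $B_y=B(y,h(y)/20)$, so that $8B_y\subset U$ for $y\in U$. Fix $\tau>0$, much smaller than $\varepsilon$, and smaller than $c_1$ if $L\neq-\Delta$. Let
$$Y=\{y\in U\cap\overline B(0,20):\ \inf_{B_y}v\ge\tau\}.$$
This set is relatively closed in $U$. In this proof, $o(1)$ refers to $\eta\to0$.

By Harnack, some $X_0\in B(2e_n,\frac12)$ has $v(X_0)\le C_\varepsilon\eta$. Also by Harnack, $h\le\frac1{10}$ on $Y$ when $\eta$ is small. Define
$$\psi(a)=\max\Big\{\phi(a),\ \sup_{y\in Y}(y_n-2|a-y'|)\Big\},\qquad D=\{|y'|<3,\ \psi(y')<y_n<10\}.$$
The function $\psi$ is 2-Lipschitz and $D\cap Y=\emptyset$. Since
$$y_n-2|a-y'|\le\phi(a)+h(y)-|a-y'|,\tag{4.2}$$
we have $\psi\le\phi+\frac1{10}$. For $z\in D$ we have $\inf_{B_z}v<\tau$, so $v_{B_z}\le C\tau\le\varepsilon/2$. If $L\ne-\Delta$, Lemma 7(4) also gives $B_z\subset\Omega$. In particular, (4.1) applies to $D$.

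*The part outside $D$.* Let $z\in U\cap B(0,1)\setminus D$. By (4.2) and the closedness of $Y$, the supremum defining $\psi(z')$ is attained at some $y\in Y$, and $|z-y|\le3h(y)$. This $y$ lies on the graph of $\psi$, and hence on $\partial D$.

Let $\Sigma$ be the union of the sets $B_y\cap\partial D$ over all such $y$. The minimum principle gives $v(X_0)\ge\tau\omega_D^{X_0}(\Sigma)$, so $\mathcal H^d(\Sigma)=o(1)$ by (4.1). Applying Vitali to the balls $B(y,4h(y))$ yields
$$\mathcal H^d_\infty(U\cap B(0,1)\setminus D)\le C\mathcal H^d(\Sigma)=o(1).$$

*The part inside $D$.* If $L\ne-\Delta$, then $v$ is a solution in $B_z$ for $z\in D$. Thus $v(z)\le C\tau\le\varepsilon$, and we are done.

Let $L=-\Delta$. Put $D_0=\{|y'|<3,\ \phi(y')<y_n<10\}$, and let $g$ be its Green function with pole $X_0$. The nonnegative superharmonic function $2v-v^2$ satisfies $-\Delta(2v-v^2)\ge2|\nabla v|^2$. By the Riesz decomposition,
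$$\int_{D_0}g|\nabla v|^2\le v(X_0)\le C_\varepsilon\eta.$$

Let $N$ be the set of $z\in U\cap B(0,1)$ with $\inf_{B_z}g\le\sqrt\eta\,h(z)$. Put $\Delta_z=B(z,2h(z))\cap\partial D_0$. The standard estimate $\omega^{X_0}_{D_0}(\Delta_z)\le Ch(z)^{d-1}\inf_{B_z}g$ from [Da] gives
$$\omega^{X_0}_{D_0}(\Delta_z)\le C\sqrt\eta\,\mathcal H^d(\Delta_z)\qquad(z\in N).$$
Take a disjoint Vitali subfamily of the balls $B(z,2h(z))$, $z\in N$. The union of the corresponding $\Delta_z$ has harmonic measure at most $C\sqrt\eta$. By (4.1), $\mathcal H^d_\infty(N)=o(1)$.

Finally, cover $D\cap B(0,1)\setminus N$ by balls $B_z$ centred on that set with bounded overlap. By Lemma 7(2),
$$\sum_z\mathcal H^d_\infty(B_z\cap\{v>\varepsilon\})\le C\varepsilon^{-2}\eta^{-1/2}\int_{D_0}g|\nabla v|^2=o(1).\qquad∎$$

## 5. Blow-ups of least density

A sequence of configurations is **admissible**, with limit $(Z,\nu)$, if:

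* $r_{0,j}\to\infty$, and $\mathcal H^d_\infty(K_j\cap B(0,R))\to0$ for every $R$;
* $K_j$ converges in the Kuratowski sense to a nonempty closed set $Z$, and $\mu_j\to\nu$ weakly.

The first condition forces the radii of the balls of $K_j$ that meet a given bounded set to tend to zero. If it holds and the $K_j$ meet a fixed ball, then by (1.1) some subsequence is admissible.

For an admissible sequence, each point of $Z$ is a limit of points of $E_j$. Therefore every bounded set lies in $E_j^*$ for large $j$, and
$$\nu(B(z,r))\approx r^d\qquad(z\in Z,\ r>0).\tag{5.1}$$
In particular $\nu|_Z\approx\mathcal H^d|_Z$ and $|Z|=0$.

Set $v_j=1$ on $K_j$. An open set $V$ is **cold** if $\int_{V\cap B(0,R)}v_j\to0$ for every $R$. We use three facts.

* By Harnack, a connected open set $V\subset\mathbb R^n\setminus Z$ is cold as soon as the infimum of $v_j$ over some compact subset of $V$ tends to zero.
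* Under (BB), every compact subset of a cold set $V\subset\mathbb R^n\setminus Z$ lies in $\Omega_j$ for large $j$, by Lemma 7(4).
* *Diagonalization.* Suppose admissible sequences have limits $(Z^k,\nu^k)$ and cold sets $V^k$. Suppose also that $Z^k\to Z\ne\emptyset$, $\nu^k\to\nu$, and $1_{V^k}\to1_V$ in $L^1_{\rm loc}$, with $V$ open. Since $0\le v\le1$, a suitable diagonal sequence is admissible, with limit $(Z,\nu)$ and with $V$ cold.

Call an admissible sequence **planar of density $\theta$** if $Z=\{y_n=0\}$, $\nu=\theta\mathcal H^d|_Z$, and $\{y_n>0\}$ is cold. If planar sequences exist, let $\theta_*$ be the infimum of their densities. It is positive by (5.1), and it is attained by diagonalization.

**Lemma 9.** *Consider an admissible sequence, an open set $O$, and a cold component $V$ of $O\setminus Z$. Then $V$ has locally finite perimeter in $O$. If no planar sequence exists, then $D1_V=0$ in $O$. Otherwise, $\nu\ge\theta_*|D1_V|$ in $O$.*

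*Proof.* The set $\partial V\cap O\subset Z$ has locally finite $\mathcal H^d$-measure. Hence $V$ has locally finite perimeter in $O$, and $|D1_V|=\mathcal H^d|_{\partial^*V}$ there [AFP, §3.5].

Write $\nu|_{\partial^*V}=\vartheta\,\mathcal H^d|_{\partial^*V}$. By differentiation of measures, almost every $z\in\partial^*V\cap O$ is a Lebesgue point of $\vartheta$ with $\nu(B(z,r)\setminus\partial^*V)=o(r^d)$. By De Giorgi's theorem, the blow-ups of $V$ at $z$ converge to a half-space with boundary $P$, and those of $|D1_V|$ converge to $\mathcal H^d|_P$. So the blow-ups of $\nu$ converge to $\vartheta(z)\mathcal H^d|_P$. Those of $Z$ converge to $P$, by (5.1) and because $\partial^*V\cap O\subset Z$.

Diagonalization and a rotation now give a planar sequence of density $\vartheta(z)$. Both claims follow. ∎

The following is the main step.

**Proposition 10.** *Suppose some admissible sequence has a nonempty cold set. Then for every $\varepsilon>0$ there is an admissible sequence with $0\in Z$, and a cold set $G\subset\mathbb R^n\setminus Z$, such that:*

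1. *every point of $B(0,1)\setminus G$ is within distance $2\varepsilon$ of $Z\cap\overline G$;*
2. *under (BB), any $y,z\in G\cap B(0,1)$ can, for all large $j$, be joined in $\Omega_j$ by a path of diameter at most $C(|y-z|+\varepsilon)$, with $C$ absolute.*

*Proof.* Suppose first that no planar sequence exists. By Lemma 9, for any ball $O$, a cold component of $O\setminus Z$ has full measure in $O$ and so equals $O\setminus Z$. Applied to large balls, this shows that $G=\mathbb R^n\setminus Z$ is cold. Applied to arbitrary balls, it then shows that every $O\setminus Z$ is connected. After a translation, (1) and (2) follow.

From now on, fix a planar sequence of density $\theta_*$. We take $j$ large and usually omit it from the notation. Choose $\Lambda_j\to\infty$ so slowly that $K_j\cap B(0,\Lambda_j)$ has $d$-content $o(1)$ and lies in $\{|y_n|\le o(1)\}$.

**Step 1. A stopping time.** We construct a tree $\mathcal T$ of half-open dyadic subcubes of $I_0=[0,1)^d$. Each $I\in\mathcal T$, of side $\ell(I)$, has a marked point $p_I\in K$ with $\pi p_I\in I$. Let $h_I$ be the last coordinate of $p_I$, and put
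$$R_I=5I\times\{|y_n-h_I|<5\ell(I)\},\qquad R_I^*=7I\times\{|y_n-h_I|<5\ell(I)\}.$$

Start with $I_0$ and a point $p_{I_0}$ with $h_{I_0}=o(1)$. Call $I$ *flat* if $|y_n-h_I|\le\ell(I)/4$ on $K\cap R_I$. If $I$ is flat and each child of $I$ meets $\pi(K\cap R_I)$, add all its children to $\mathcal T$, with marked points in $K\cap R_I$. Otherwise call $I$ a *stopping cube*.

If $I$ has parent $\hat I$, then $R_I^*\subset R_{\hat I}$. Since $\hat I$ is flat,
$$|y_n-h_I|\le\ell(I)\qquad(y\in K\cap R_I^*).\tag{5.2}$$
This also holds for $I_0$. All $h_I$ are $o(1)$, uniformly in $I$.

Since $K_j$ converges to the plane, the largest side of a stopping cube tends to zero. A point of $I_0$ lying in no stopping cube belongs to $\pi(K\cap\overline{R_{I_0}})$. So the stopping cubes cover $I_0$ up to measure $o(1)$.

We claim that
$$|y_n-h_I|\le\max\{\ell(I),\tfrac12\operatorname{dist}(y',I)\}\qquad(I\in\mathcal T,\ y\in K\cap B(0,\Lambda_j)).\tag{5.3}$$
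If $y\notin R_{I_0}$, the left side is $o(1)$ and $\operatorname{dist}(y',I)\ge2$. Otherwise let $J\supset I$ be the smallest cube of $\mathcal T$ with $y\in R_J$. If $J=I$, use (5.2). If $J\ne I$, let $J'$ be the child of $J$ containing $I$. Since $J$ is flat, the heights of $y$, $p_I$ and $p_{J'}$ differ by at most $\ell(J)/2$. Since $y\notin R_{J'}$, it follows that $y'\notin5J'$. Hence $\operatorname{dist}(y',I)\ge\ell(J)$, which proves (5.3).

**Step 2. Smallness of $v$ above most stopping cubes.** Put
$$W_I^\pm=I\times\{2\ell(I)<\pm(y_n-h_I)<4\ell(I)\},\qquad m_I^\pm=\inf_{W_I^\pm}v.$$
By (5.2) and Harnack, $m_I^\pm\approx m_{\hat I}^\pm$. Define
$$U^\pm=\bigcup_{I\in\mathcal T}\{y:\ \pm(y_n-h_I)>\ell(I)+\operatorname{dist}(y',I)\}.$$
These sets are bounded by 1-Lipschitz graphs, and they miss $K\cap B(0,\Lambda_j)$ by (5.3). For $J\in\mathcal T$, the boundary of $U^\pm$ passes within $\ell(J)$ of $p_J$, and $W_J^\pm$ lies in $U^\pm$ at distance at least $\ell(J)/2$ from that boundary. Apply Lemma 8 with $r=(6+d)\ell(J)$ and project. For either sign we obtain:

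> **(V)** If $J=J_j\in\mathcal T$ and $m_J^\pm\to0$, then for all $a\in J$ outside a set of measure $o(|J|)$, we have $v=o(1)$ uniformly on $\{y\in U^\pm:\ y'=a,\ |y_n-h_J|\le5\ell(J)\}$.

Since the upper half-space is cold, (V) applies to $I_0$ with the plus sign.

Next cover $K\cap B(0,\Lambda_j)$ by balls $B_i$ with $\sum r_i^d=o(1)$, and let $f=\sum1_{\pi B_i}$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator on $\mathbb R^d$. For $a\in I$ and $\ell(I)\le r\le\Lambda_j/2$,
$$\mathcal H^d_\infty(K\cap B(p_I,r))\le\sum_{B_i\cap B(p_I,r)\ne\emptyset}\min(r_i,r)^d\le Cr^d\mathcal Mf(a).$$

Call a stopping cube $I$ *regular* if
$$m_I^+\le\varepsilon_j\qquad\text{and}\qquad\mathcal H^d_\infty(K\cap B(p_I,r))\le\varepsilon_jr^d\quad\text{for }\ell(I)\le r\le\Lambda_j/2.$$
By (V) and the weak $(1,1)$ inequality, we can choose positive $\varepsilon_j\to0$ so that the regular cubes cover $I_0$ up to measure $o(1)$.

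Suppose $J_j\in\mathcal T$ contains a regular cube. Translate and dilate so that $J_j=[0,1)^d$ and $h_{J_j}=0$. A subsequence of the resulting configurations is admissible. We call this *rescaling at $J_j$*.

**Step 3. A stopping cube without a hole has excess mass.** For $0<\delta\le\frac14$, say that $I$ has a *$\delta$-hole* if some path in $R_I^*$ joins $W_I^+$ to $W_I^-$ at distance at least $\delta\ell(I)$ from $K$. If a child of $I$ misses $\pi(K\cap R_I)$, a vertical segment gives a $\frac14$-hole. Hence a stopping cube without a $\delta$-hole is not flat.

Put $\sigma_j(Q)=\mu_j(Q\times(-1,1))$, so that $\sigma_j(I_0)\to\theta_*$.

*Claim.* There is $\gamma>0$ such that, for every $\lambda>0$ and $k\in\mathbb N$, some $\delta>0$ has the following property. For large $j$, every regular cube $I$ without a $\delta$-hole satisfies
$$\sigma_j(7I)\ge(\theta_*+\gamma)|7I|,\qquad\sigma_j(Q)\ge(\theta_*-\lambda)|Q|\tag{5.4}$$
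for all dyadic $Q\subset I$ with $\ell(Q)=2^{-k}\ell(I)$.

Consider any sequence of regular cubes $I_l$, belonging to indices $j_l\to\infty$, that have no $\delta_l$-holes, where $\delta_l\to0$. It suffices to find a subsequence along which
$$\liminf\frac{\sigma_{j_l}(7I_l)}{|7I_l|}>\theta_*,\qquad\liminf\frac{\sigma_{j_l}(Q_l)}{|Q_l|}\ge\theta_*$$
for dyadic subcubes $Q_l$ in any fixed relative position. The first inequality gives $\gamma$ by contradiction, and the second then gives the rest of the claim.

Rescale at $I_l$, and let $(Z,\nu)$ now denote the new limit. Put $O=\operatorname{int}(7I_0)\times(-5,5)$. By (5.2), $Z\cap O\subset\{|y_n|\le1\}$. The set $Z\cap O$ contains a point of height 0. Since the $I_l$ are not flat, it also contains a point with $|y_n|\ge\frac14$.

Let $V$ be the component of $O\setminus Z$ containing $O\cap\{y_n>1\}$. It is cold, by regularity. It is disjoint from $O\cap\{y_n<-1\}$, since otherwise a path in $V$ would give $\delta$-holes for a fixed $\delta$. Thus $D_n1_V(Q\times(-5,5))=|Q|$ for every open cube $Q\subset7I_0$. By Lemma 9,
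$$\nu(Q\times(-5,5))\ge\theta_*|D1_V|(Q\times(-5,5))\ge\theta_*|Q|.$$

Suppose equality holds throughout for $Q=\operatorname{int}(7I_0)$. Then $\nu=\theta_*|D1_V|=\theta_*D_n1_V$ in $O$. So $1_V$ is almost everywhere a nondecreasing function of $y_n$ alone, and $\nu|_O$ is carried by one horizontal plane. This contradicts (5.1) at the two points found above. Hence $\nu(O)>\theta_*|7I_0|$. Lower semicontinuity of mass on open sets proves the claim.

**Step 4. Many stopping cubes have holes.** Call a stopping cube $I$ *exceptional* if $7I\not\subset I_0$, or if $7I$ meets a stopping cube $I'$ with $\ell(I')>2^k\ell(I)$. In the second case $I$ lies within $C2^{-k}\ell(I')$ of $\partial I'$. So the exceptional cubes have total measure at most $C2^{-k}+o(1)$. Fix $k$ with $C2^{-k}\le\frac14$, put $\lambda=5^{-d}\gamma/4$, and take $\delta$ from the claim.

Let $\mathcal G$ be the family of regular cubes with a $\delta$-hole. We show that
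$$\liminf_j\sum_{I\in\mathcal G}|I|>0.\tag{5.5}$$
If not, then along a subsequence the regular cubes without $\delta$-holes cover $I_0$ up to measure $o(1)$. By Vitali, we can select non-exceptional cubes among them whose dilates $7I$ are disjoint and have union $T\subset I_0$ with $|T|\ge5^{-d}/2$.

If a $k$-th generation descendant of a stopping cube meets a selected $7I$, then its side is at most $\ell(I)$, so it lies in $7I$. Hence $I_0\setminus T$ is, up to measure $o(1)$, a disjoint union of cubes $Q$ satisfying the second inequality in (5.4). Summing,
$$\sigma_j(I_0)\ge(\theta_*+\gamma)|T|+(\theta_*-\lambda)(1-|T|)-o(1)\ge\theta_*+\lambda-o(1).$$
This contradicts $\sigma_j(I_0)\to\theta_*$ and proves (5.5).

**Step 5. A scale at which both sides are cold.** Put $m_I=m_I^++m_I^-$. Harnack through the hole gives $m_I\le C_\delta\varepsilon_j$ for $I\in\mathcal G$. So the maximal cubes $J\in\mathcal T$ with $m_J\le\sqrt{\varepsilon_j}$ cover all cubes of $\mathcal G$. They are disjoint. By (5.5), one of them, $J=J_j$, satisfies
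$$\sum_{I\in\mathcal G,\ I\subset J}|I|\ge c|J|,$$
with $c>0$ independent of $j$.

For these cubes $I$, the ratio $\ell(I)/\ell(J)$ tends to zero uniformly. For $J=I_0$ this was shown in Step 1. Otherwise it follows from
$$\sqrt{\varepsilon_j}<m_{\hat J}\le C_\delta\,(\ell(J)/\ell(I))^C\varepsilon_j.$$

Apply (V) to $J$ with both signs. Retain the cubes $I\in\mathcal G$, $I\subset J$, that contain a point $a_I$ satisfying both conclusions. They have total measure at least $(c-o(1))|J|$.

Rescale at $J_j$, with limit $(Z,\nu)$. Along a further subsequence, the sets of marked points of retained cubes converge in the Hausdorff metric to a compact set $S\subset Z$. Since the retained cubes shrink, $|\pi S|\ge c$. Define
$$G^\pm=\bigcup_{p\in S}\{y:\ \pm(y_n-p_n)>\tfrac12|y'-p'|\},\qquad G=G^+\cup G^-.$$
By (5.3), $G\cap Z=\emptyset$. The sets $G^+$ and $G^-$ are disjoint, since otherwise a point of $S$ would lie in $G$. Any $y,z\in G^\pm$ are joined in $G^\pm$ by two segments through $y\pm4|y-z|e_n$.

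Fix $p\in S$ and $0<t<1$, and choose retained cubes $I=I_j$ with $p_I\to p$. By (V), $v=o(1)$ on the vertical segments from $(a_I,p_n\pm t)$ to $W_I^\pm$. Their outer endpoints converge to $p\pm te_n\in G^\pm$. Hence both $G^+$ and $G^-$ are cold.

Under (BB), Lemma 7(4) shows that these segments lie in $\Omega_j$. By Harnack and Lemma 7(4), so do the sets $W_I^\pm$ and the path through the hole. Therefore
$$p+te_n\text{ and }p-te_n\text{ are joined in }\Omega_j\cap B(p,2t)\text{ for large }j.\tag{5.6}$$

**Step 6. Conclusion.** Translate to a point of $S$ whose projection is a density point of $\pi S$, and dilate by a large fixed factor. We may then assume that $0\in S$ and $\operatorname{dist}(a,\pi S)\le\varepsilon$ for $|a|\le1$. Property (5.6) still holds for small $t$.

Given $q\in B(0,1)\setminus G$, choose $p\in S$ with $|p'-q'|\le\varepsilon$. Then $|p_n-q_n|\le\varepsilon/2$, and $p\in Z\cap\overline G$. This proves (1).

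For two points of the same $G^\pm$, the two segments above give (2). If $y\in G^+$ and $z\in G^-$, the segment $[y,z]$ contains a point $q\notin G$. Choose $p$ as before and a small $t\le\varepsilon$. Join $y$ to $p+te_n$ in $G^+$, join $z$ to $p-te_n$ in $G^-$, and use (5.6). ∎

## 6. Proof of Proposition 6

Suppose the proposition fails with $\eta=1/j$ at points $X_j$. Rescale so that $X_j=0$ and $\operatorname{dist}(0,K_j)=1$. A subsequence is admissible, and $B(0,1)$ is cold.

Take the sequence given by Proposition 10, with $\varepsilon$ small in terms of the fixed constants. There are points $x_j\in E_j$ with $x_j\to0$, and
$$\{y\in B(0,1):\ \operatorname{dist}(y,Z)>2\varepsilon\}\ \text{ is cold.}\tag{6.1}$$
We derive a contradiction in each case.

### Case (a)

By (5.1), the points of $B(0,\frac12)$ within $3\varepsilon$ of $Z$ are covered by $C\varepsilon^{-d}$ balls of radius $4\varepsilon$. By (6.1) and Lemma 7(3), the rest of $F_j\cap B(0,\frac12)$ has $d$-content, and hence $s$-content, tending to zero. Thickness at $x_j$ gives $c_04^{-s}\le C\varepsilon^{s-d}$. This is false for small $\varepsilon$.

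### Case (c)

Triangulate the cube $Q$ of side $1/n$ centred at 0 with mesh at most $\varepsilon$. By Proposition 10, we can move each vertex into $G$ by at most $3\varepsilon$. For large $j$, we can then replace each edge by a path in $\Omega_j$ of diameter at most $C\varepsilon$. For small $\varepsilon$, Lemma 4 gives $\frac12Q\subset\Omega_j$. But $x_j\in\frac12Q\setminus\Omega_j$.

### Case (b)

We again omit $j$. Put
$$M=1000/c_0,\qquad\Lambda=300M,\qquad\kappa=1/(100M).$$
Use dyadic cubes $Q$ on $\Gamma$, with centres $x_Q\in Q$, indexed so that $\operatorname{diam}Q\le\ell(Q)$ and $\mu(Q)\approx\ell(Q)^d$.

We use the bilateral corona decomposition [HMM, Lemma 2.2]. Its proof combines two theorems of David and Semmes [DS] and applies for all $d\ge1$. It partitions the cubes into *trees* with these properties.

* Each tree has a top cube $T$ containing all its cubes, and includes every cube lying between one of its cubes and $T$.
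* The tops satisfy $\sum_{T\subset R}\mu(T)\le C\mu(R)$ for every cube $R$.
* Each tree either is a single cube or has an associated $\kappa$-Lipschitz graph, in suitable coordinates. In the latter case, for every $Q$ in the tree, each point of $\Gamma\cap B(x_Q,2\Lambda\ell(Q))$ is within $\kappa\ell(Q)$ of the graph, and each point of the graph in that ball is within $\kappa\ell(Q)$ of $\Gamma$.

Fix a dyadic length $\ell_0\le1/(4\Lambda)$, and take $\varepsilon\le\ell_0$. The *roots* are the boundedly many cubes of side $\ell_0$ that meet $B(0,5\ell_0)$. We consider only roots and their descendants, and we cut the trees at the roots. Define
$$Y_Q=\{y\in B(x_Q,M\ell(Q)):\operatorname{dist}(y,\Gamma)\ge10\ell(Q)\},\qquad m(Q)=\sup_{y\in Y_Q}\ \inf_{B(y,\ell(Q))}v.$$
For large $j$ the sets $Y_Q$ cover $B(0,\ell_0)\setminus\Gamma$. By (6.1), $m(Q)\to0$ for the roots. Note also that
$$Y_Q\subset B(x_R,2M\ell(R))\quad\text{whenever $Q$ is $R$ or a descendant of $R$.}\tag{6.2}$$

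**Clean cubes.** Call $Q$ *clean* if, for $R=Q$ and for each ancestor $R$ up to the root, $K\cap B(x_R,\Lambda\ell(R))$ lies within $\kappa\ell(R)$ of $\Gamma$. The balls of $K$ are centred on $\Gamma$. So if the condition fails at $R$, then $K$ fills a fixed proportion of $B(x_R,2\Lambda\ell(R))\subset B(0,1)$. By Lemma 3, the union of the unclean cubes has $d$-content $o(1)$, and hence $\mu$-measure $o(1)$.

If $Q$ is clean and $Q_1$ is a child of $Q$, then
$$m(Q_1)\le Cm(Q).\tag{6.3}$$
Indeed, follow the John path from $y\in Y_{Q_1}$ until time $10\ell(Q)/c_0$. It ends in $Y_Q$. At time $t$ its distance from $\Gamma$ is at least $\max\{c_0t,5\ell(Q)-t\}\ge2c_0\ell(Q)$. Its distance from $K$ is therefore at least $c_0\ell(Q)$, and Harnack applies.

**One tree.** Let $\mathcal S$ be the family of clean cubes of a tree with clean top $T$. We claim that for every $\lambda\in(0,\frac12)$ there is $\eta>0$ such that $m(T)<\eta$ implies
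$$\mathcal H^d_\infty\Big(\{v>\tfrac12\}\cap\bigcup_{Q\in\mathcal S}Y_Q\Big)\le\lambda\mu(T),\qquad
\mu\Big(\bigcup_{Q\in\mathcal S,\ m(Q)>\lambda}Q\Big)\le\lambda\mu(T).\tag{6.4}$$
For a single cube this follows from Lemma 7(3). Otherwise, let $y_n=\phi(y')$ be the associated graph, and put
$$w(a)=\inf_{Q\in\mathcal S}\big(\ell(Q)+|a-\pi x_Q|\big),\qquad U^\pm=\{\pm(y_n-\phi(y'))>w(y')/M\}.$$
The sets $U^\pm$ are bounded by 1-Lipschitz graphs.

We check that they miss $K\cap B(x_T,\Lambda\ell(T))$. Let $y$ lie in this set and let $Q\in\mathcal S$. Let $R$ be the smallest cube between $Q$ and $T$ with $y\in B(x_R,\Lambda\ell(R))$. Cleanness and the graph approximation give $|y_n-\phi(y')|\le4\kappa\ell(R)$. Minimality of $R$ gives
$$\ell(R)\le\ell(Q)+|y-x_Q|\le\ell(Q)+2|y'-\pi x_Q|+6\kappa\ell(R).$$
Hence $\ell(R)\le4(\ell(Q)+|y'-\pi x_Q|)$. Taking the infimum over $Q$ yields $|y_n-\phi(y')|\le16\kappa w(y')\le w(y')/M$, as required.

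Next let $Q\in\mathcal S$ and $y\in Y_Q$. Then $y$ is at distance at least $9\ell(Q)$ from the graph, while $w/M\le2\ell(Q)$ on $\pi B(y,2\ell(Q))$. So $B(y,2\ell(Q))\subset U^+\cup U^-$. Moreover, both points $x_T\pm20\ell(T)e_n$ belong to $Y_T$.

We can therefore apply Lemma 8 on both sides, with $p\in\partial U^\pm$ satisfying $\pi p=\pi x_T$, and with $r=2M\ell(T)$. It shows that the part of $\{v>\lambda\}$ lying in the balls $B(y,\ell(Q))$, for $Q\in\mathcal S$ and $y\in Y_Q$, has content $o(\mu(T))$ as $\eta\to0$. This gives the first inequality in (6.4). If $m(Q)>\lambda$, then one of the balls $B(y,\ell(Q))$ lies entirely in $\{v>\lambda\}$, and its $2M$-fold dilate contains $Q$. Lemma 3 now gives the second inequality.

**Summing over trees.** The *level* of a tree is the number of tops that are proper ancestors of its top. Tops of the same level are disjoint. Their unions decrease with the level, so by the packing condition the tops of level $N$ have total measure at most $C/N$.

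We claim that, for each fixed $N$ and $\eta>0$, the clean tops of level $N$ with $m(T)\ge\eta$ have total measure $o(1)$ as $j\to\infty$. This holds for $N=0$. By (6.3), such a top of level $N+1$ has a clean parent with $m\ge\eta/C$ in a tree of level $N$. The induction hypothesis and the second inequality in (6.4), with $\lambda$ arbitrarily small, give the claim for $N+1$.

Now apply the first inequality in (6.4) to all trees of level less than $N$ whose tops are clean and satisfy $m(T)<\eta$. Cover the sets $Y_Q$ of all remaining cubes using (6.2). We obtain
$$\limsup_j\mathcal H^d_\infty\big(\{v>\tfrac12\}\cap B(0,\ell_0)\setminus(K\cup\Gamma)\big)\le CN\lambda+C/N.$$
Let $\lambda\to0$ and then $N\to\infty$. The limit is zero.

The set $\{v>\frac12\}\cap B(0,\ell_0)\setminus K$ is open, and $|\Gamma|=0$. Lemma 3, applied to the balls contained in this set, shows that its content also tends to zero. Together with $K\cap B(0,\ell_0)$ and an $\mathcal H^d$-null set, it covers $F\cap B(0,\ell_0)$. Thus $\mathcal H^d_\infty(F_j\cap B(0,\ell_0))\to0$, which contradicts $d$-thickness at $x_j$.

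This proves Proposition 6, and hence Theorem 1. ∎
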